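\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\def\A{\mathcal A}\def\D{\mathcal D}\def\K{\mathcal K}\def\M{\mathcal M}
\def\R{\mathcal R}\def\C{\mathbb C}\def\PP{\mathbb P}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\End}{End}

\title{Rigidity and Linearisation of Involutive Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A smooth involutive system of partial differential equations with an irreducible symbol is shown to be linear in suitable coordinates, unless its characteristic variety is a hypersurface or a scroll. Here irreducibility includes a normality condition; the order and the numbers of variables are arbitrary. The same method shows that a scalar equation of order at least two with an irreducible principal symbol has a generalised symmetry beyond the contact symmetries only if it is linearisable.
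\end{abstract}

\tableofcontents

\section{Introduction}

A system with more equations than unknowns has many solutions only if its equations fit together. Cartan's notion of involution makes this precise \cite{BCGGG,Seiler}, and Vessiot recast it in terms of a distribution on the equation. Fesser and Seiler \cite{FS} proved that Vessiot's step-by-step construction works exactly for involutive systems. They also advocated his distribution as a tool for the further analysis of such systems, in particular of their symmetries.

These theories test a given system. They do not tell us which involutive systems exist. Linear ones abound, since every finitely generated graded module over a polynomial ring yields one. Non-linear ones are hard to find. There are classifications in low dimensions, beginning with Cartan \cite{Cartan}, criteria for compatibility \cite{KL}, and tests for the linearisability of a given system \cite{KB}. The familiar non-linear examples with an irreducible characteristic variety of higher codimension come from the theory of integrable systems. Dispersionless hierarchies lead to rational normal curves \cite{FK}, and higher-dimensional self-duality equations \cite{Ward} to products $\PP^1\times\PP^{k-1}$.

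We show that this scarcity has a general cause. Under a condition on the symbol alone (Definition~\ref{def:irr}), a formally integrable system can be non-linear in an essential way only if its characteristic variety is a hypersurface, as for a determined system, or a one-parameter family of linear spaces, as in the examples just mentioned. In every other case a point or contact transformation makes it linear (Theorem~\ref{thm:main}). For instance, any two compatible scalar equations of orders at least two in five or more variables are linearisable, if their principal symbols meet transversally. We know of no earlier general result of this kind.

A second scarcity concerns generalised symmetries. They are common in two independent variables, and it has long been expected that non-degenerate non-linear equations in more variables have none. This expectation is the classical counterpart of the Coleman--Mandula theorem \cite{CM}. It has been confirmed for individual systems, notably the Einstein and the Yang--Mills equations \cite{AT,Poh}. We prove it for all scalar equations of order at least two with an irreducible principal symbol, and we give a version for systems (Theorem~\ref{thm:sym}).

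Both results come from one obstruction, a form of the Atiyah class \cite{Atiyah}. Its leading part is supported on the variety of three-wave resonances. The idea that quadratic terms can be removed away from resonances belongs to normal form theory \cite{Shatah}. The idea that additional invariants force the interactions on the resonance varieties to vanish is due to Coleman and Mandula and to Zakharov and Schulman \cite{ZS}. What we add is that a Hartogs argument keeps the normal form local, and that removing the quadratic terms along all formal solutions at once already linearises the system exactly.

Sections~\ref{sec:contact} and~\ref{sec:char} prepare the formal theory and the projective geometry. Section~\ref{sec:conn} characterises linearisability by the existence of a connection. The two theorems follow in Sections~\ref{sec:main} and~\ref{sec:sym}. Two longer computations are deferred to appendices. Repeated indices are summed.

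\section{The contact module}\label{sec:contact}

Let $\R_q\subseteq J_q\pi$ be a smooth formally integrable equation in the independent variables $x^1,\dots,x^n$ and the dependent variables $u^1,\dots,u^m$. Every involutive equation is formally integrable, and we shall not need more. We write $\R_k$ for the prolongations and projections of $\R_q$. We assume that they are manifolds, that the maps between them are surjective submersions, and that there are no equations of order zero.

We work on the part of the infinite prolongation $\R_\infty$ above a ball in some $\R_k$ with $k\ge q$. Let $\A$ be the ring of smooth functions of finite order on it. Let $\D=\A[D_1,\dots,D_n]$ be the ring of operators in the total derivatives, filtered by order.

The \emph{contact module} $\Omega$ is spanned over $\A$ by the restrictions to $\R_\infty$ of the forms $\theta^\alpha_\mu=du^\alpha_\mu-u^\alpha_{\mu+1_i}dx^i$. The forms with $|\mu|\le k$ span a submodule $\Omega_k$. Together with the $dx^i$ it spans the cotangent bundle of $\R_k$, and $\Omega_{q-1}$ is the annihilator of the Vessiot distribution on $\R_q$. The $D_i$ act on forms by Lie derivatives. On functions and contact forms, $d=dx^i\wedge D_i+d_V$, where the vertical differential $d_V$ commutes with the $D_i$.

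Let $1^\alpha$ denote the basis vectors of $\D^m$. The map $1^\alpha\mapsto\theta^\alpha$ gives an exact sequence of filtered $\D$-modules
\[
0\longrightarrow\K\longrightarrow\D^m\longrightarrow\Omega\longrightarrow0 .
\]
Here $\K$ is generated by the linearised equations. Formal integrability implies $\K_k=\D_{k-q}\K_q$ for $k\ge q$.

The \emph{symbol module} $\M=\gr\Omega$ is a graded module over $\A[\xi_1,\dots,\xi_n]$, whose component $\M_k$ is dual to the geometric symbol of $\R_k$. Its complexified fibre at a point is a graded module $M$ over $S=\C[\xi]$, generated by $M_0=\C^m$.

Tensor powers $\Omega^{\otimes j}$ are taken over $\A$. They are $\D$-modules by the Leibniz rule and are filtered by total order. The fibre of $\gr\Omega^{\otimes j}$ is $M^{\otimes j}$, a module over the polynomials in $j$ covectors. \emph{The symbol of an operator in $\D$ acts on it through the sum of these covectors.} For $j=2$ we call the covectors $\xi$ and $\eta$.

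A $\D$-linear map has \emph{degree at most $e$}, if it raises the filtration by at most $e$. It then has a symbol, a map of the graded modules, which vanishes exactly when the degree is at most $e-1$. Every $\D$-linear map from $\D^m$ or $\K$ to $\Omega^{\otimes j}$ has finite degree.

\section{The characteristic variety}\label{sec:char}

Let $I\subset S$ be the annihilator of $M$ and $\Xi\subseteq\C^n$ its zero set. The \emph{characteristic variety} is $X=\PP\Xi\subseteq\PP^{n-1}$. As a further regularity condition, we assume that the Hilbert function of $I$ does not depend on the point. For $m=1$ this is automatic.

\begin{definition}\label{def:irr}
The equation has an \emph{irreducible symbol}, if the following holds at every point.
\begin{enumerate}
\item[(i)] The ideal $I$ is non-zero and prime and contains no linear form.
\item[(ii)] The module $M$ satisfies Serre's condition $(S_2)$: it is torsion-free over $S/I$ and equals the intersection of its localisations at the primes of height one.
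\item[(iii)] Every rational function $f$ on $\Xi$ which is homogeneous of degree one and satisfies $fM\subseteq M$ is a linear form.
\end{enumerate}
\end{definition}

From now on the symbol is irreducible. By (i), the cone $\Xi$ spans $\C^n$ and is not a linear space. In particular $\dim X\ge1$, and $\Xi$ is not closed under addition. We write $K$ for the function field of $\Xi$.

\begin{example}\label{ex:irr}
For $m=1$ we have $M=S/I$, so (iii) is automatic, and (ii) holds whenever $S/I$ is a Cohen--Macaulay or a normal domain. Thus a single scalar equation of order at least two has an irreducible symbol if, and only if, its principal symbol is an irreducible polynomial over $\C$.

For any $m$, condition (iii) holds if $S/I$ is normal, since $f$ is integral over $S/I$. Given (i), condition (ii) holds for every involutive first-order system whose Cartan characters all equal $m$ or $0$. Indeed, $M$ is then free over a polynomial subring of $S$.
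\end{example}

Condition (ii) says that $M$ is reflexive over a Noether normalisation of $S/I$. Reflexivity is preserved by tensor products over $\C$. Hence \emph{$M^{\otimes j}$ satisfies $(S_2)$ over the domain $(S/I)^{\otimes j}$}. This directs our attention to the divisors contained in the \emph{resonance variety}
\[
Z=\{(\xi,\eta)\in\Xi\times\Xi:\ \xi+\eta\in\Xi\}\subsetneq\Xi\times\Xi .
\]
A \emph{resonance divisor} is a component of $Z$ of codimension one in $\Xi\times\Xi$. We call $X$ a \emph{scroll}, if it is swept out by a one-parameter family of linear spaces of dimension $\dim X-1$. Curves count as scrolls.

We use three classical facts about an irreducible variety $X$ of dimension $k\ge1$ which spans $\PP^{n-1}$ and is not linear.
\begin{enumerate}
\item[(F1)] If $X$ is not a hypersurface, then a general secant meets $X$ in only two points.
\item[(F2)] If $X$ is a hypersurface, then the monodromy group of its intersection with a transversal line is the full symmetric group.
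\item[(F3)] If $k\ge2$ and $X$ contains a family of lines of dimension $2k-3$, then $X$ is a quadric hypersurface or a scroll.
\end{enumerate}
The first two are the general and the uniform position theorems \cite[Chapter~III]{ACGH}, applied to a general curve section of $X$. The third is a theorem of B.~Segre; see \cite{Rogora}.

\begin{proposition}\label{prop:res}
A resonance divisor $Z'$ is of one of two kinds.
\begin{enumerate}
\item[(a)] It contains $(a\xi,b\xi)$ for all $\xi\in\Xi$ and $a,b\in\C$, and $X$ is a quadric hypersurface or a scroll.
\item[(b)] The variety $X$ is a hypersurface of degree at least three. The divisor $Z'$ is the closure of the set of pairs for which $[\xi]$, $[\eta]$, $[\xi+\eta]$ are distinct points of $X$ on a line transversal to $X$.
\end{enumerate}
In both cases each of the maps $\xi$, $\eta$, $\xi+\eta$ from $Z'$ to $\Xi$ is dominant.
\end{proposition}

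\begin{proof}
Let $k=\dim X$, so that $\dim Z'=2k+1$. Suppose first that $Z'$ is invariant under separate rescalings of $\xi$ and $\eta$. Then the span of each pair in $Z'$ lies in $\Xi$. Hence the $GL_2$-orbit of $Z'$ is an irreducible subset of $Z$, and so it equals $Z'$. If $Y$ is the closure of the first projection of $Z'$, then $Z'\subseteq Y\times Y$. Counting dimensions gives $Y=\Xi$. It follows that $Z'$ contains all pairs $(a\xi,b\xi)$.

If $k=1$, then $X$ is a scroll. If $k\ge2$, then the linearly dependent pairs form a set of dimension $k+2<2k+1$. So a general pair in $Z'$ spans a line in $X$. These lines form a family of dimension $2k+1-4$, and (F3) applies.

Otherwise the rescalings of $Z'$ are dense in $\Xi\times\Xi$. Then a general secant meets $X$ in a third point. By (F1), $X$ is a hypersurface of degree at least three, and a general pair in $Z'$ spans a general line. By (F2), the triples of distinct points of $X$ on transversal lines form an irreducible variety. Each such triple determines $(\xi,\eta)$ up to a common factor. This proves (b).
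\end{proof}

\section{Compatible connections}\label{sec:conn}

We call the equation \emph{linearisable}, if near every point of $\R_\infty$ it can be transformed into a linear, possibly inhomogeneous, equation. The transformation is a point transformation for $m\ge2$ and a contact transformation for $m=1$.

\begin{definition}
A \emph{compatible connection} is an additive map $\nabla\colon\Omega\to\Omega\otimes\Omega$ which commutes with all $D_i$ and satisfies $\nabla(f\alpha)=d_Vf\otimes\alpha+f\nabla\alpha$.
\end{definition}

\begin{example}
The equation $u_{ii}+u_iu_i=0$ has the compatible connection determined by $\nabla\theta=-\theta\otimes\theta$. The form $d_V(e^u)$ is parallel, and $e^u$ satisfies the Laplace equation.
\end{example}

We shall see that every compatible connection arises in a similar way. The reason is that its torsion and its curvature have to vanish.

\begin{lemma}\label{lem:van}
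Let $j\ge2$ and let $\psi\colon\D^m\to\Omega^{\otimes j}$ be $\D$-linear. If $\psi|_\K$ has degree at most $e$, then so has $\psi$. In particular, every $\D$-linear map $\Omega\to\Omega^{\otimes j}$ is zero.
\end{lemma}

\begin{proof}
Suppose that $\psi$ has degree at most $e'$, where $e'>e$. At each point its symbol vanishes on $IS^m$. So the image of the symbol is annihilated by every $g\in I$, evaluated at the sum of the $j$ covectors. For some $g$ this function is non-zero on $\Xi^j$, as $\Xi$ is not closed under addition. Since $M^{\otimes j}$ is torsion-free, the symbol is zero and $e'$ can be lowered.
\end{proof}

The torsion $\Omega\to\Lambda^2\Omega$ and the curvature $\Omega\to\Lambda^2\Omega\otimes\Omega$ of a compatible connection are $\A$-linear and commute with the $D_i$. By Lemma~\ref{lem:van} both are zero. Since $d_V\theta^\alpha=0$, the tensors $\nabla\theta^\alpha$ are symmetric. Furthermore,
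\[
\hat\nabla\alpha=dx^i\otimes D_i\alpha+\nabla\alpha
\]
is a flat connection on the bundle $\Omega$ over $\R_\infty$, and the alternating part of $\hat\nabla\alpha$ is $d\alpha$.

So far $\nabla$ could involve derivatives of any order. The next result, proved in Appendix~\ref{app:order}, excludes this.

\begin{proposition}\label{prop:order}
For a compatible connection there are forms $\omega^i\in\Omega_1$ such that $\nabla\alpha-\omega^i\otimes D_i\alpha\in\Omega\otimes\Omega_0$ for all $\alpha\in\Omega_0$. If $m\ge2$, then $\omega^i\in\Omega_0$.
\end{proposition}

\begin{theorem}\label{thm:crit}
A formally integrable equation with an irreducible symbol is linearisable if, and only if, it locally possesses a compatible connection.
\end{theorem}

\begin{proof}
For a linear equation, $\nabla\theta^\alpha_\mu=0$ defines a compatible connection. The associated $\hat\nabla$ is flat and agrees with the Lie derivative along the span of the $D_i$. These two properties survive a point or contact transformation. In the new coordinates, the vertical part of $\hat\nabla$ is therefore a compatible connection.

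Conversely, let $\nabla$ be given and put $\epsilon^i=dx^i+\omega^i$. For $\alpha\in\Omega_0$ and a vector field $W$ on $\R_\infty$, Proposition~\ref{prop:order} gives
\[
\hat\nabla_W\alpha\equiv\epsilon^i(W)\,D_i\alpha \mod\Omega_0 .
\]
Since $I$ contains no linear form, $\hat\nabla_W$ preserves $\Omega_0$ exactly when all $\epsilon^i(W)$ vanish. By flatness, such fields $W$ are closed under the Lie bracket. So the forms $\epsilon^i$, which live on some $\R_k$, satisfy the Frobenius condition. Locally they span the same codistribution as $n$ differentials $dy^1,\dots,dy^n$.

Along the fibres of $y$, the connection $\hat\nabla$ restricts to a flat connection on the bundle $\Omega_0$ of rank $m$. Its coefficients have finite order, so we may choose a local frame $\vartheta^\alpha$ which is parallel along these fibres. As there is no torsion, the $\vartheta^\alpha$ are closed on the fibres. Hence
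\[
\vartheta^\alpha=dw^\alpha-w^\alpha_i\,dy^i
\]
for some functions $w^\alpha$ and $w^\alpha_i$.

We have $\epsilon^i(D_j)=\delta^i_j$. So the span of the $D_j$ has a basis $D'_j$ with $D'_jy^i=\delta^i_j$, and these fields commute. Put $w^\alpha_\mu=D'^\mu w^\alpha$ and
\[
\vartheta^\alpha_\mu=D'^\mu\vartheta^\alpha=dw^\alpha_\mu-w^\alpha_{\mu+1_i}dy^i .
\]
The forms $\vartheta^\alpha_\mu$ with $|\mu|\le k$ span $\Omega_k$. If $m\ge2$, then $\omega^i\in\Omega_0$, so $dy$ and $dw$ have the same span as $dx$ and $du$. Thus $(y,w)$ is a point transformation. If $m=1$, then $\R_1=J_1\pi$ by (i) and $\omega^i\in\Omega_1$. Now $(y,w,w_i)$ are coordinates on $J_1\pi$, and they define a contact transformation.

If $W$ is tangent to the fibres of $y$, then so is $[W,D'_j]$. By flatness and induction, all $\vartheta^\alpha_\mu$ are therefore parallel along the fibres. Select a basis $\vartheta^\beta_\nu$ of $\Omega_q$ among them. Each remaining form with $|\mu|\le q$ is a combination $\vartheta^\alpha_\mu=a^{\alpha\nu}_{\mu\beta}\vartheta^\beta_\nu$, whose coefficients must be constant along the fibres. Integration along the fibres gives
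\[
w^\alpha_\mu=a^{\alpha\nu}_{\mu\beta}(y)\,w^\beta_\nu+g^\alpha_\mu(y).
\]
Since $y$ and the selected $w^\beta_\nu$ are coordinates on $\R_q$, these linear equations describe $\R_q$.
\end{proof}

\section{The linearisation theorem for overdetermined systems}\label{sec:main}

We now try to construct a compatible connection by prescribing the values $\nabla\theta^\alpha=B^\alpha\in\Omega\otimes\Omega$. Any choice of $B$ defines a map
\[
\nabla_B\colon\D^m\to\Omega\otimes\Omega,\qquad
aD^\mu1^\alpha\longmapsto d_Va\otimes\theta^\alpha_\mu+aD^\mu B^\alpha .
\]
It commutes with the $D_i$. It also satisfies $\nabla_B(fv)=d_Vf\otimes\bar v+f\nabla_Bv$, where $\bar v$ is the image of $v$ in $\Omega$. Thus the restriction $\kappa_B=\nabla_B|_\K$ is $\D$-linear, and $\nabla_B$ induces a compatible connection exactly when $\kappa_B=0$. The map $\kappa_0$ sends the linearisation of an equation to its second Fr\'echet derivative.

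Suppose that $\kappa_B$ has degree at most $e$. At a given point, its symbol is an $S$-linear map $\varphi$ from the kernel of $S^m\to M$ to $M\otimes M$. Choose $g\in I$ such that $g(\xi+\eta)$ does not vanish identically on $\Xi\times\Xi$, and set
\begin{equation}\label{eq:ext}
\bar\varphi(v)=\frac{\varphi(gv)}{g(\xi+\eta)},\qquad v\in S^m .
\end{equation}
This does not depend on $g$, because
\[
g'(\xi+\eta)\varphi(gv)=\varphi(gg'v)=g(\xi+\eta)\varphi(g'v).
\]
The map $\bar\varphi$ is the unique $S$-linear extension of $\varphi$ with values in the rational sections of $M\otimes M$. By \eqref{eq:ext}, it is regular outside $Z$.

\begin{lemma}\label{lem:step}
Assume that at each point $\bar\varphi$ has no pole along any resonance divisor. Then $\kappa_{B'}$ has degree at most $e-1$ for some $B'$.
\end{lemma}

\begin{proof}
The elements $\bar\varphi(1^\alpha)$ lie in every localisation of $M\otimes M$ at a prime of height one. By $(S_2)$, they lie in $(M\otimes M)_e$. They form the unique solution of the finite linear system which expresses that $\bar\varphi=\varphi$ on $\gr\K$ up to degree $q$. This system has smooth real coefficients, so its solution is smooth and real. Choose tensors $C^\alpha\in(\Omega\otimes\Omega)_e$ with these symbols, and put $B'=B-C$. For $e<0$ the argument shows that $\varphi=0$.
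\end{proof}

\begin{theorem}\label{thm:main}
Let $\R_q$ be a smooth formally integrable equation with an irreducible symbol. Assume that at each point its characteristic variety is neither a hypersurface nor a scroll. Then $\R_q$ is linearisable.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:res} there are no resonance divisors. Starting with $B=0$, we apply Lemma~\ref{lem:step} until the degree of $\kappa_B$ is less than $-q$. Then $\kappa_B$ vanishes on $\K_q$ and hence on $\K$. Now Theorem~\ref{thm:crit} applies.
\end{proof}

\begin{corollary}
Consider a formally integrable system of $c\ge2$ equations of orders $q_1,\dots,q_c\ge2$ for one function of $n\ge c+3$ variables. Assume that at each point their principal symbols generate $I$ and meet transversally in $\PP^{n-1}$. Then the system is locally contact equivalent to a linear one.
\end{corollary}

\begin{proof}
The variety $X$ is a smooth complete intersection of dimension at least two. So $S/I$ is a Cohen--Macaulay domain, and the symbol is irreducible. Suppose that $X$ is a scroll. Then a general surface section of $X$ is covered by lines. By adjunction, its canonical class has degree at most $-2$ on a moving line. But this degree equals $\sum q_j-c-3\ge c-3\ge-1$.
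\end{proof}

Scrolls do carry non-linear systems, in arbitrarily high dimension and codimension.

\begin{example}
Let $u(x^1,\dots,x^k,y^1,\dots,y^k)$ be a square matrix of size at least two, where $k\ge2$. The equations
\[
u_{x^jy^i}-u_{x^iy^j}+[u_{x^i},u_{x^j}]=0,\qquad i<j,
\]
say that the operators $\partial_{y^i}-\lambda\partial_{x^i}+u_{x^i}$ commute. For $k=2$ this is a form of the self-dual Yang--Mills equation. The ideal $I$ is generated by the maximal minors of a generic $2\times k$ matrix. Its syzygies lift to the Bianchi identities, so the system is formally integrable. The module $M$ is free over the normal ring $S/I$, and $X=\PP^1\times\PP^{k-1}$.

The second derivative of the equation with the indices $i,j$ has the symbol $(\xi_{x^i}\eta_{x^j}-\xi_{x^j}\eta_{x^i})[\,\cdot\,,\cdot\,]$. A compatible connection would make this a multiple of the corresponding minor evaluated at $\xi+\eta$. Comparing the terms of bidegree $(1,1)$ shows that it is not. So the system is not linearisable.
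\end{example}

\section{The linearisation theorem for systems with a higher symmetry}\label{sec:sym}

A \emph{generalised symmetry} of order $N\ge1$ is a derivation $E$ of $\A$ which annihilates the $x^i$, commutes with the $D_i$, and whose characteristics $Q^\alpha=Eu^\alpha$ are functions on $\R_N$. Its Lie derivative $L$ raises the filtration of $\Omega$ by at most $N$. At each point it induces an endomorphism $s$ of $M$ of degree $N$, the \emph{symbol} of $E$. We show that such a symmetry removes the poles which are still possible for hypersurfaces and scrolls.

\begin{theorem}\label{thm:sym}
Let $\R_q$ be a smooth formally integrable equation with an irreducible symbol. Suppose that it has a generalised symmetry of order $N\ge2$ whose symbol is injective at every point. Then $\R_q$ is linearisable in each of the following cases:
\begin{enumerate}
\item[(1)] $m=1$;
\item[(2)] $X$ is not a hypersurface of degree at least three;
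\item[(3)] $X$ is a hypersurface of degree at least four, and $M$ has rank one over $S/I$.
\end{enumerate}
\end{theorem}

\begin{proof}
As in the proof of Theorem~\ref{thm:main}, it suffices to verify the hypothesis of Lemma~\ref{lem:step} at each step.

Choose elements $\tilde Q^\alpha\in\D^m$ of order at most $N$ which map to $d_VQ^\alpha$. We lift $L$ to $\D^m$ by
\[
\tilde L(aD^\mu1^\alpha)=E(a)D^\mu1^\alpha+aD^\mu\tilde Q^\alpha .
\]
This lift preserves $\K$, and its symbol $\tilde s$ induces $s$. Since $Ld_V=d_VE$, the map $\psi=L\nabla_B-\nabla_B\tilde L$ is $\A$-linear and hence $\D$-linear. Its restriction to $\K$ is $L\kappa_B-\kappa_B\tilde L$, of degree at most $e+N$. By Lemma~\ref{lem:van}, the same bound holds for $\psi$. Put $s'=s\otimes1+1\otimes s$. The symbol of $\psi$ extends $s'\varphi-\varphi\tilde s$. By the uniqueness of extensions,
\begin{equation}\label{eq:inter}
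s'\bar\varphi-\bar\varphi\tilde s\quad\text{takes its values in }M\otimes M .
\end{equation}

Let $Z'$ be a resonance divisor, $\mathcal O$ its local ring in $\Xi\times\Xi$, and $F$ the corresponding localisation of $M\otimes M$. By the last assertion of Proposition~\ref{prop:res}, the ring $\mathcal O$ contains three copies of $K$, and $F$ is free over $\mathcal O$. The class of $\bar\varphi$ modulo $F$ is a map $\hat\varphi$ defined on $K\otimes_SM$. It is linear over the copy of $K$ belonging to $\xi+\eta$. By \eqref{eq:inter}, it satisfies $s'\hat\varphi=\hat\varphi s$.

Let $\chi_\xi$ be the characteristic polynomial of $s$ over $K$, with the roots $\lambda_i(\xi)$. These are non-zero and homogeneous of degree $N$. The Cayley--Hamilton theorem gives $\chi_{\xi+\eta}(s')\hat\varphi=0$. So there is no pole along $Z'$, provided that
\begin{equation}\label{eq:det}
\det\chi_{\xi+\eta}(s')=\prod_{i,j,l}\bigl(\lambda_i(\xi)+\lambda_j(\eta)-\lambda_l(\xi+\eta)\bigr)
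\end{equation}
does not vanish identically on $Z'$.

Let $Z'$ be of kind (a). At a pair $(a\xi,b\xi)$ with general $\xi$, the factors of \eqref{eq:det} are $a^N\lambda_i+b^N\lambda_j-(a+b)^N\lambda_l$. As $N\ge2$ and $\lambda_l\ne0$, they are non-zero for general $a$ and $b$. This proves the theorem in case (2).

Now let $Z'$ be of kind (b), with $\deg X\ge4$ and $M$ of rank one. Then $s$ is a non-zero rational function on $\Xi$. Suppose that $s(\xi)+s(\eta)=s(\xi+\eta)$ on $Z'$. Take a general plane section of $X$ and a local parametrisation $[\gamma(t)]$ at a general point of it. The tangent at $t=0$ is simple and meets the curve transversally in $\deg X-2\ge2$ further points, at which $s$ is regular. Write such a point as $[\gamma'(0)+c\gamma(0)]$. The chord through $[\gamma(0)]$ and $[\gamma(t)]$ meets the curve at a nearby point $[\zeta_t]$, where
\[
t\zeta_t+(1-tc_t)\gamma(0)=\gamma(t),\qquad c_t\to c\quad\text{as }t\to0 .
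\]
Additivity gives $t^Ns(\zeta_t)+(1-tc_t)^Ns(\gamma(0))=s(\gamma(t))$. Since $N\ge2$, the terms of first order in $t$ yield
\[
(s\circ\gamma)'(0)=-Nc\,s(\gamma(0)).
\]
This holds for two different values of $c$. Hence $s$ vanishes at a general point, a contradiction. This proves case (3).

In case (1), only the divisor of kind (b) for a cubic hypersurface remains. Here \eqref{eq:det} can vanish, as it does for $X=\{\xi_1^2\xi_3=\xi_2^3\}$ and $s=\xi_1^2\xi_2$. Appendix~\ref{app:cubic} excludes a pole by means of four-wave resonances.
\end{proof}

\begin{corollary}
Consider a smooth scalar equation of order at least two whose principal symbol is everywhere irreducible over $\C$. If no open part of it is contact equivalent to a linear equation, then all its generalised symmetries have order at most one. In other words, they are contact symmetries.
\end{corollary}

\begin{proof}
Here $M=S/I$, so every non-zero symbol is injective. By Theorem~\ref{thm:sym}, the symbol of a symmetry of order $N\ge2$ vanishes everywhere. So the symmetry locally has order $N-1$.
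\end{proof}

The corollary covers every second-order equation whose symbol has rank at least three. It cannot apply in two independent variables, where every symbol factors. This leaves room for equations such as the sine-Gordon equation.

\section{Conclusions}

Among the involutive systems with an irreducible symbol, non-linearity is confined to two types of characteristic varieties, hypersurfaces and scrolls. For all others, the pair formed by $\R_q$ and its Vessiot distribution is locally that of a linear system. The construction of flat Vessiot connections, which in \cite{FS} leads to a quasi-linear system, can then be replaced by a linear problem. It suffices to find one solution of the linear system and finitely many solutions of its homogeneous part whose $q$-jets at a point form a basis of the fibre. The linearising transformation itself requires only linear algebra and the integration of ordinary differential equations. No analyticity is involved.

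We have not treated reducible or non-reduced characteristic varieties, nor underdetermined systems. Thus evolution equations of higher order and gauge theories without a gauge condition are not covered. For several dependent variables, Theorem~\ref{thm:sym} also leaves open the symmetries with a non-injective symbol and those hypersurfaces which fall under neither (2) nor (3). It is natural to ask, finally, whether every non-linearisable system whose characteristic variety is a scroll of codimension at least two has a Lax representation, as the familiar examples do.

\appendix

\section{Proof of Proposition~\ref{prop:order}}\label{app:order}

Choose a basis $(\omega_a)$ of $\Omega$ adapted to the filtration and write $\nabla=\sum_a\omega_a\otimes\nabla_a$. Take $e\ge1$ with $\nabla\Omega_0\subseteq\Omega\otimes\Omega_e$. As $\nabla$ commutes with the $D_i$, each $\nabla_a$ raises the filtration by at most $e$. It induces an $\A[\xi]$-linear endomorphism $b_a$ of $\M$ of degree $e$. Only finitely many $b_a$ are non-zero.

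Let $r\ge2$ be the least degree occurring in $I$. Choose $P=P^\mu D^\mu\in\D$ of order $r$ whose symbol $p$ is at each point a non-zero element of $I$. Then $P\Omega_k\subseteq\Omega_{k+r-1}$, so $P$ induces an operator $\tau$ of degree $r-1$ on $\M$. This is the transport operator of \cite{GQS}. For homogeneous $f\in\A[\xi]$, the commutator $[\tau,f]$ is multiplication by the Poisson bracket $\{p,f\}\in\A[\xi]$.

For $\alpha\in\Omega_k$ we have
\[
\nabla(P\alpha)=P(\nabla\alpha)+d_VP^\mu\otimes D^\mu\alpha .
\]
We expand $P(\nabla\alpha)$ by the Leibniz rule and reduce modulo $\Omega\otimes\Omega_{k+e+r-2}$. Only the terms with at most one derivative on the first factor survive. We obtain
\begin{equation}\label{eq:transport}
\sum_a\omega_a\otimes[\tau,b_a]+\sum_{a}D_i\omega_a\otimes\frac{\partial p}{\partial\xi_i}\,b_a+\delta_{e1}\,d_Vp=0 ,
\end{equation}
where $d_Vp\in\Omega\otimes\A[\xi]$. By the minimality of $r$, some derivative of $p$ is not in $I$. As $I$ contains no linear form, the function
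\[
h(\xi,\eta)=\xi_i\,\frac{\partial p}{\partial\xi_i}(\eta)
\]
is non-zero on $\Xi\times\Xi$. Hence multiplication by $h$ is injective on $M\otimes_\C V$ for every $K$-vector space $V$.

Suppose that $e\ge2$ and that some $b_a$ is non-zero. Let $j$ be the highest order of an $\omega_a$ with $b_a\neq0$. The part of \eqref{eq:transport} of order $j+1$ in the first factor reads
\begin{equation}\label{eq:top}
h\cdot\sum_{\operatorname{ord}\omega_a=j}[\omega_a]\otimes b_a=0 .
\end{equation}
We evaluate this at each point, with $V=\End_K(K\otimes_SM)$. It follows that these $b_a$ vanish, a contradiction. Thus we may take $e=1$.

Suppose next that some $b_a$ is not multiplication by a linear form in $\A[\xi]$. Let $j$ be the highest order of an $\omega_a$ with this property. We now evaluate \eqref{eq:transport} in $V=\End_K(K\otimes_SM)/K$. The term $d_Vp$ and the terms with $\operatorname{ord}\omega_a>j$ are scalar and drop out, so \eqref{eq:top} holds again. Thus the $b_a$ occurring in it are scalar at every point. By condition (iii) they are linear forms. These forms depend smoothly on the point, because $S_1$ acts faithfully on $M_0$. This is again a contradiction.

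Consequently $\sum_a\omega_a\otimes b_a=\omega^i\otimes\xi_i$ for some $\omega^i\in\Omega$, which is the asserted congruence. The tensors $\nabla\theta^\alpha\in\Omega\otimes\Omega_1$ are symmetric, so they lie in $\Omega_1\otimes\Omega_1$. Hence $\omega^i\in\Omega_1$.

Finally, let $o^i\in M_1$ be the classes of the $\omega^i$ at some point, and suppose that they are not all zero. Symmetry gives
\[
o^i\otimes\xi_iv=\xi_iv\otimes o^i\qquad\text{for all }v\in M_0 .
\]
For $v\ne0$ the elements $\xi_iv$ are linearly independent. So $o^i=A_v^{ij}\xi_jv$ with a non-zero symmetric matrix $A_v$. For two non-zero vectors $v$, $v'$ we get $A_v(\xi,\eta)v=A_{v'}(\xi,\eta)v'$ for every $\eta\in\C^n$. Hence $v'=fv$, where
\[
f(\xi)=\frac{A_v(\xi,\eta)}{A_{v'}(\xi,\eta)}\qquad\text{on }\Xi\times\Xi .
\]
The right side is symmetric in $\xi$ and $\eta$, so $f$ is constant. Thus $m=1$. \qed

\section{Proof of Theorem~\ref{thm:sym} for a cubic symbol}\label{app:cubic}

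Let $m=1$ and $I=(p)$ with $\deg p=3$. The system is then a single third-order equation $\Phi=0$, with a linearisation $\ell$. We regard the elements of $\D^{\otimes j}$ as $j$-linear differential operators. Passing from $\D$ to $\Omega$ in one factor means that the corresponding argument $v$ is subject to $\ell v=0$. We then say that this argument is \emph{on shell}.

We have $\kappa_B(\ell)=\Phi''+\ell B$. Since $\Phi''$ is symmetric, all $B$ produced by Lemma~\ref{lem:step} may be chosen symmetric. Put $d=e+3$ and $k=\varphi(p)$, so that $\bar\varphi(1)=k/p(\xi+\eta)$. By transversality, $p(\xi+\eta)$ has a simple zero along the divisor $Z'$ of kind (b). It therefore suffices to prove that $k$ vanishes on $Z'$. In this appendix $\xi_1,\xi_2,\xi_3$ denote three covectors, and we write
\[
\zeta_{ij}=\xi_i+\xi_j,\qquad \sigma=\xi_1+\xi_2+\xi_3 .
\]

\emph{Step 1: the Taylor expansion.} Extend $Q$ to the jet bundle, and let $s$ be the symbol of its linearisation. Then $E\Phi=\Lambda\Phi$ for a total differential operator $\Lambda$. We replace $u$ by $u+v$, with $u$ on $\R_\infty$, and expand to third order in $v$:
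\[
\hat\Phi=\ell v+\tfrac12\Phi_2(v,v)+\tfrac16\Phi_3(v,v,v),\qquad
\hat Ev=Q_1v+\tfrac12Q_2(v,v)+\tfrac16Q_3(v,v,v).
\]
The derivation $\hat E$ acts as $E$ on the coefficients and commutes with the $D_i$. It satisfies
\begin{equation}\label{eq:sym}
\hat E\hat\Phi=\bigl(\Lambda_0+\Lambda_1(v)+\cdots\bigr)\hat\Phi .
\end{equation}
An identity of this form, with the same $\ell$, $Q_1$ and $\Lambda_0$, persists under the substitution $v\mapsto v+\frac12B(v,v)$. It also persists if we replace $\hat\Phi$ by $\hat\Phi-C(v)\hat\Phi$, where $C(v)$ is an operator depending linearly on $v$. These operations change $\Phi_2$ by $\ell B$ and by an arbitrary symmetric operator vanishing on shell. So we may assume that $\Phi_2$ has order at most $d$ even off shell, with a symbol extending $k$.

The linear part of \eqref{eq:sym} is $\ell Q_1+E(\ell)=\Lambda_0\ell$. Hence $\Lambda_0$ has order $N$ and symbol $s$. Put $T=L-\Lambda_0$, where $L$ acts as $E$ on the coefficients and as $Q_1$ on each argument. Then $T\ell=\ell(L-Q_1)$. On bilinear and on trilinear operators, $T$ has the respective symbols
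\[
t_2=s(\xi)+s(\eta)-s(\xi+\eta),\qquad t_3=s(\xi_1)+s(\xi_2)+s(\xi_3)-s(\sigma).
\]

\emph{Step 2: $t_3$ is not a zero divisor in $R=(S/I)^{\otimes3}/(p(\sigma))$.} The ring $R$ is a complete intersection, so it has no embedded primes. We claim that its zero set is irreducible. Three general points of $X$ span a general plane, which meets $X$ in an irreducible curve. So exactly one component dominates $X^3$.

Any other component is invariant under separate rescalings of the $\xi_i$. Hence all $p(\zeta_{ij})$ vanish on it. Having codimension one in $\Xi^3$, it equals $Z''\times\Xi$ for a resonance divisor $Z''$. But $p(\zeta_{13})$ does not vanish on this set, since $Z''$ dominates $\Xi$. This proves the claim. Finally, $t_3$ is non-zero at a general triple of proportional covectors, because $N\ge2$.

\emph{Step 3: the quadratic terms.} With $w$ on shell, the quadratic part of \eqref{eq:sym} reads
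\[
\ell Q_2(v,w)+(T\Phi_2)(v,w)=\Lambda_1(w)\ell v .
\]
If $v$ is on shell too, then the right side vanishes. As $p(\xi+\eta)$ is not a zero divisor, $Q_2$ has order at most $d+N-3$ on shell. For arbitrary $v$ we may therefore write $Q_2(v,w)=H(v,w)+C'(w)\ell v$, where $H$ has order at most $d+N-3$. Put $G(w)=\Lambda_1(w)-\ell\circ C'(w)$. Then
\[
G(w)\ell v=\ell H(v,w)+(T\Phi_2)(v,w).
\]
So $G$ also has total order at most $d+N-3$. The symbols $g$ and $h$ of $G$ and $H$ satisfy
\begin{equation}\label{eq:gh}
g(\xi,\eta)\,p(\xi)=p(\xi+\eta)\,h(\xi,\eta)+t_2(\xi,\eta)\,k(\xi,\eta)
\end{equation}
for all $\xi\in\C^n$ and $\eta\in\Xi$.

\emph{Step 4: the cubic terms.} With all arguments on shell, the cubic part of \eqref{eq:sym} gives
\begin{equation}\label{eq:cubic}
T\Phi_3+\sum_{\rm cyc}\Bigl(\Phi_2\bigl(H(v_1,v_2),v_3\bigr)-G(v_3)\Phi_2(v_1,v_2)\Bigr)\in\ell\,\Omega^{\otimes3} .
\end{equation}
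The sum has order at most $2d+N-3$. Suppose that $\Phi_3$ has order greater than $2d-3$, with the symbol $k_3$. Then $t_3k_3=0$ in $R$ at each point, so $k_3$ is divisible by $p(\sigma)$ by Step~2. We may thus lower the order of $\Phi_3$ by subtracting an element of $\ell\,\Omega^{\otimes3}$. Since $T$ preserves this space, \eqref{eq:cubic} remains valid. Hence we may assume that $\Phi_3$ has order at most $2d-3$.

Taking symbols in \eqref{eq:cubic}, we get $t_3k_3+\sum_{\rm cyc}x_{12}=0$ in $R$, where
\[
x_{12}=k(\zeta_{12},\xi_3)\,h(\xi_1,\xi_2)-g(\zeta_{12},\xi_3)\,k(\xi_1,\xi_2).
\]
We apply \eqref{eq:gh} at $(\xi_1,\xi_2)$ and at $(\zeta_{12},\xi_3)$. As $t_2(\xi_1,\xi_2)+t_2(\zeta_{12},\xi_3)=t_3$, we find in $R$
\[
p(\zeta_{12})\,x_{12}=-t_3\,k(\xi_1,\xi_2)\,k(\zeta_{12},\xi_3).
\]
Multiplying by the three factors $p(\zeta_{ij})$ and cancelling $t_3$, we arrive at
\begin{equation}\label{eq:four}
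k_3\,p(\zeta_{12})p(\zeta_{13})p(\zeta_{23})
=\sum_{\rm cyc}k(\xi_1,\xi_2)\,k(\zeta_{12},\xi_3)\,p(\zeta_{13})p(\zeta_{23}) .
\end{equation}

\emph{Step 5: evaluation.} Take general points $z_1,z_2,z_3\in X$. They lie on an irreducible plane cubic, whose smooth points form a group in which collinear triples have sum zero. Choose representatives $\xi_i$ of the $z_i$ such that $\zeta_{12}\in\Xi$ and $\sigma\in\Xi$, and put $z_4=[\sigma]$. Then $z_1+z_2=z_3+z_4$. Both $(\xi_1,\xi_2)$ and $(\zeta_{12},\xi_3)$ are general points of $Z'$.

If $\zeta_{13}=\sigma-\xi_2$ were in $\Xi$, we would also have $z_1+z_3=z_2+z_4$. This gives $2z_2=2z_3$, which is false for general points. So $p(\zeta_{13})\ne0$, and likewise $p(\zeta_{23})\ne0$. Now \eqref{eq:four} reduces to $k(\xi_1,\xi_2)\,k(\zeta_{12},\xi_3)=0$. Hence $k$ vanishes on $Z'$. \qed

\begin{thebibliography}{99}

\bibitem{AT} Anderson I.M., Torre C.G., Classification of local generalized symmetries for the vacuum Einstein equations, \emph{Comm. Math. Phys.} \textbf{176} (1996), 479--539.

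\bibitem{ACGH} Arbarello E., Cornalba M., Griffiths P.A., Harris J., Geometry of algebraic curves, Vol.~I, Springer, New York, 1985.

\bibitem{Atiyah} Atiyah M.F., Complex analytic connections in fibre bundles, \emph{Trans. Amer. Math. Soc.} \textbf{85} (1957), 181--207.

\bibitem{BCGGG} Bryant R.L., Chern S.S., Gardner R.B., Goldschmidt H.L., Griffiths P.A., Exterior differential systems, Springer, New York, 1991.

\bibitem{Cartan} Cartan \'E., Sur les syst\`emes en involution d'\'equations aux d\'eriv\'ees partielles du second ordre \`a une fonction inconnue de trois variables ind\'ependantes, \emph{Bull. Soc. Math. France} \textbf{39} (1911), 352--443.

\bibitem{CM} Coleman S., Mandula J., All possible symmetries of the $S$ matrix, \emph{Phys. Rev.} \textbf{159} (1967), 1251--1256.

\bibitem{FK} Ferapontov E.V., Kruglikov B., Dispersionless integrable hierarchies and $GL(2,\mathbb R)$ geometry, \emph{Math. Proc. Cambridge Philos. Soc.} \textbf{170} (2021), 129--154.

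\bibitem{FS} Fesser D., Seiler W.M., Existence and construction of Vessiot connections, \emph{SIGMA} \textbf{5} (2009), 092.

\bibitem{GQS} Guillemin V., Quillen D., Sternberg S., The integrability of characteristics, \emph{Comm. Pure Appl. Math.} \textbf{23} (1970), 39--77.

\bibitem{KL} Kruglikov B., Lychagin V., Compatibility, multi-brackets and integrability of systems of PDEs, \emph{Acta Appl. Math.} \textbf{109} (2010), 151--196.

\bibitem{KB} Kumei S., Bluman G.W., When nonlinear differential equations are equivalent to linear differential equations, \emph{SIAM J. Appl. Math.} \textbf{42} (1982), 1157--1173.

\bibitem{Poh} Pohjanpelto J., Classification of generalized symmetries of the Yang--Mills fields with a semi-simple structure group, \emph{Differential Geom. Appl.} \textbf{21} (2004), 147--171.

\bibitem{Rogora} Rogora E., Varieties with many lines, \emph{Manuscripta Math.} \textbf{82} (1994), 207--226.

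\bibitem{Seiler} Seiler W.M., Involution: the formal theory of differential equations and its applications in computer algebra, Springer, Berlin, 2010.

\bibitem{Shatah} Shatah J., Normal forms and quadratic nonlinear Klein--Gordon equations, \emph{Comm. Pure Appl. Math.} \textbf{38} (1985), 685--696.

\bibitem{Ward} Ward R.S., Completely solvable gauge-field equations in dimension greater than four, \emph{Nuclear Phys.~B} \textbf{236} (1984), 381--396.

\bibitem{ZS} Zakharov V.E., Schulman E.I., Degenerative dispersion laws, motion invariants and kinetic equations, \emph{Phys.~D} \textbf{1} (1980), 192--202.

\end{thebibliography}

\end{document}
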